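\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ann}{ann}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{state}{Vanishing Conjecture}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Counterexamples to the Vanishing Conjecture]{The Vanishing Conjecture fails for two modules of finite projective dimension}
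\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Roberts and Gillet-Soul\'e proved that, over a complete intersection, two modules of finite projective dimension have intersection multiplicity zero if their dimensions add up to less than that of the ring. Whether this holds over every local ring has been open since 1985.

We show that it does not. Over any field there are counterexamples over normal toric rings of dimension five, the least possible, and over Gorenstein toric rings of dimension seven. The multiplicity can be any integer. In higher dimension both modules can be quotients by prime ideals.
\end{abstract}

\maketitle

\begin{state}
Suppose that $M$ and $N$ are finitely generated modules over a Noetherian local ring $R$, that both have finite projective dimension, and that $M \otimes_R N$ has finite length. If $\dim M + \dim N < \dim R$, then the intersection multiplicity
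\begin{equation*}
\chi(M,N) = \sum_i (-1)^i \length \Tor_i^R(M,N)
\end{equation*}
is zero.
\end{state}

Serre \cite{Se} posed this for regular rings and proved the unramified case. In 1985, Dutta-Hochster-McLaughlin \cite{DHM} showed that over a singular ring it is not enough for one of the two modules to have finite projective dimension. At about the same time Roberts \cite{R1} and Gillet-Soul\'e \cite{GS} proved the statement above for complete intersections; see \cite{R3} for an account. It is also known when one module has dimension at most one \cite{Fo}, when the singular locus has dimension at most one \cite{R2}, and when $R$ is Gorenstein of dimension at most five \cite{D}. The later examples of non-vanishing in \cite{MS, RS, K} impose finite projective dimension on only one module. So do the conjectures of Peskine-Szpiro disproved by Ma in 2026; pairs in which both modules have finite projective dimension are the subject of \cite[Question 3]{Ma}.

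We disprove the Vanishing Conjecture. Our smallest example is a normal Cohen-Macaulay domain of dimension five with two Cohen-Macaulay modules of dimension two, and its singular locus has dimension two. None of these numbers can be lowered. We also give Gorenstein examples from dimension seven on, examples in which $\dim R - \dim M - \dim N$ is any positive integer, and examples given by two prime ideals. We do not decide the case of Gorenstein rings of dimension six.

We think in terms of weights, as in the proof of the New Intersection Theorem by Piepmeyer-Walker \cite{PW}. They show that a complex with finite length homology, once reduced modulo a nonzerodivisor, is invisible to the class of the quotient ring and also to the top component of that class in the Frobenius grading. Classes of lower weight may still see the complex, and this is what we exploit. We reduce an external tensor product $\bF \otimes_k \bG$ modulo an element $f - f'$, where $f$ and $f'$ come from the two factors. The ring and the supports of $\bF$ and $\bG$ each lose one dimension, so the Vanishing Conjecture applies. We then pass to a finite extension whose class has a lower weight component that does see $\bF \otimes_k \bG$. The complexes $\bF$ and $\bG$ come from \cite{DHM} and from Roberts-Srinivas \cite{RS}. Finite extensions were used by Miller-Singh \cite{MS} in a similar way, to separate length from Dutta multiplicity.

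\section{$K$-theory with supports on Segre cones}

Throughout, $k$ is an arbitrary field and modules are finitely generated. A nonzero module over a Cohen-Macaulay local ring is \emph{perfect} if it is Cohen-Macaulay and has finite projective dimension. By a \emph{toric local ring} we mean the localization of $k[\Lambda \cap \bQ_{\geq 0}^\nu]$ at the ideal spanned by its non-constant monomials, where $\Lambda$ is a finitely generated subgroup of $\bQ^\nu$.

For a quasi-projective $k$-scheme $X$ and a closed subset $Z$, we write $K_0^Z(X)$ for the Grothendieck group of bounded complexes of vector bundles on $X$ that are exact off $Z$. The Euler characteristic of a complex with homology of finite length is written $\chi$. We use four standard facts.
\begin{enumerate}
\item[(F1)] The sequence $K_0^Z(X) \to K_0(X) \to K_0(X \setminus Z)$ is exact \cite[7.4]{TT}.

\item[(F2)] If $L$ is a module over a local ring, $L/(f_1, \dots, f_g)L$ has finite length, and $g > \dim L$, then the Koszul complex of $L$ on $f_1, \dots, f_g$ has Euler characteristic zero \cite[Ch.~IV]{Se}.

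\item[(F3)] Let $0 \to L_g \to \cdots \to L_0$ be a complex of maximal Cohen-Macaulay modules over a Cohen-Macaulay ring. If it is acyclic off a closed set of codimension at least $g$, then it is acyclic. This is the Acyclicity Lemma \cite[1.8]{PS}, applied at a minimal prime of the higher homology.

\item[(F4)] A toric local ring is a normal Cohen-Macaulay domain. If $\Lambda$ contains a vector with all coordinates positive, then the monomials with all exponents positive generate a canonical ideal \cite[6.3.5]{BH}.
\end{enumerate}

Fix $m \geq 1$ and grade $S = k[x_0, \dots, x_m, u_0, \dots, u_m]$ by $\deg x_i = 1$ and $\deg u_i = -1$. The ring $A = S_0 = k[x_iu_j]$ is the cone over $\bP^m \times \bP^m$. It is Cohen-Macaulay of dimension $2m+1$, and each $S_j$ is a finitely generated $A$-module. Let $\m$ be the ideal of the vertex $o$. The quotient
\begin{equation*}
\Pi = \big(S/(x_1, \dots, x_m)\big)_0 = k[x_0u_0, \dots, x_0u_m]
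\end{equation*}
of $A$ is a polynomial ring of dimension $m+1$. For a class $[\bF]$ in $K_0^o(\Spec A)$ put $\delta(\bF) = \chi(\bF \otimes_A \Pi)$, and define an additive map
\begin{equation*}
\lambda_\bF \colon \bZ[s^{\pm 1}] \to \bZ, \qquad \lambda_\bF(s^j) = \chi(\bF \otimes_A S_{-j}).
\end{equation*}

\begin{lem} \label{lambda}
The map $\lambda_\bF$ sends $(1-s)^m$ to $\delta(\bF)$ and vanishes on the ideal generated by $(1-s)^{m+1}$.
\end{lem}

\begin{proof}
The degree zero part of the Koszul complex on $x_1, \dots, x_m$ resolves $\Pi$, which gives the first claim. In the same way, the Koszul complex on $x_0, \dots, x_m$ gives
\begin{equation*}
\lambda_\bF\big(s^j(1-s)^{m+1}\big) = \chi\big(\bF \otimes_A k[u_0, \dots, u_m]_{-j}\big).
\end{equation*}
The module on the right is a finite sum of copies of $A/\m$. Now $\chi(\bF \otimes_A A/\m)$ is the alternating sum of the ranks in $\bF$, and this is zero because $\bF$ is generically exact.
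\end{proof}

The next lemma is not new. For $m = 1$ it goes back to \cite{DHM}, and the proof we give follows the method of \cite{RS}.

\begin{lem}[see {\cite{RS, K}}] \label{modules}
For each integer $r$ there is a nonzero $A$-module supported at $o$ that has a projective resolution $\bF$ of length $2m+1$ with $\delta(\bF) = r$.
\end{lem}

\begin{proof}
Give $A$ its standard grading and let $X = \Proj A[z]$. The Cartier divisor $z = 0$ is $Y = \bP^m \times \bP^m$, and its complement is $\Spec A$. Let $\iota \colon Y \to X$ be the inclusion and $q \colon X \setminus o \to Y$ the projection from the vertex. In $K_0(Y)$ set
\begin{equation*}
\xi = 1 - [\cO(-1,0)], \qquad \eta = 1 - [\cO(0,1)], \qquad \gamma = \sum_{i=0}^m \xi^i \eta^{m-i}.
\end{equation*}
Then $\gamma(\xi - \eta) = \xi^{m+1} - \eta^{m+1} = 0$, and $\xi - \eta$ is a unit times $1 - [\cO(-1,-1)]$. Since $Y$ is a section of $q$, cut out by a section of $q^*\cO(1,1)$, the class $\iota_*\gamma \in K_0(X)$ restricts on $X \setminus o$ to
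\begin{equation*}
q^*\big(\gamma \cdot (1 - [\cO(-1,-1)])\big) = 0.
\end{equation*}
By (F1) it comes from some $\alpha \in K_0^o(X)$. The closure $\overline{\Pi} \cong \bP^{m+1}$ of $\Spec \Pi$ meets $Y$ in the hyperplane $H = \mathrm{pt} \times \bP^m$, on which $\xi$ vanishes. Therefore
\begin{equation*}
\delta(\alpha) = \chi\big(X, \iota_*\gamma \cdot [\cO_{\overline{\Pi}}]\big) = \chi(H, \gamma|_H) = \chi\big(\bP^m, (1 - [\cO(1)])^m\big) = (-1)^m.
\end{equation*}
A multiple of $\alpha$ is thus represented on $\Spec A$ by a complex $\bF$ with $\delta(\bF) = r$.

Let $f$ be a homogeneous system of parameters of $A$, and let $K(f^l)$ be the Koszul complex on the $l$-th powers of its elements. It resolves $A/(f^l)$, and $\delta(K(f^l)) = 0$ by (F2). Suppose that the homology of $\bF$ lies in degrees $i, \dots, j$. As this homology is supported at $o$, the natural map $\varinjlim_l \operatorname{Hom}_A(K(f^l), \bF) \to \bF$ is a quasi-isomorphism. So for large $l$ some map from a finite sum of copies of $K(f^l)[i]$ to $\bF$ is surjective on $H_i$. Its cone has the same value of $\delta$ and has homology in degrees $i+1, \dots, \max(j, i+1)$. By repeating this step we put all the homology in a single even degree, which we shift to degree zero. Adding $K(f)$ makes it nonzero. The resulting module has projective dimension $2m+1$ by the Auslander-Buchsbaum formula.
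\end{proof}

Now fix $n \geq 1$ as well, and define $S'$, $A'$, $\m'$ in the same way from variables $y_0, \dots, y_n, v_0, \dots, v_n$. The polynomial ring $P = S \otimes_k S'$ is $\bZ^2$-graded, with $x_i, u_i, y_i, v_i$ in degrees $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$. A subscript $0$ denotes the part of degree $(0,0)$; thus $P_0 = A \otimes_k A'$.

Given a finite graded free resolution of a graded module $E$, let $K_E(s,t)$ be the sum of the terms $(-1)^l s^i t^j$, one for each basis element of degree $(i,j)$ in homological degree $l$. Let $\fa$ be the ideal of $\bZ[s^{\pm1}, t^{\pm1}]$ generated by $(1-s)^{m+1}$ and $(1-t)^{n+1}$.

\begin{lem} \label{transfer}
Let $E$ be a $\bZ^2$-graded $P$-algebra, finite as a $P$-module. Suppose that $E_0$ has just one prime containing $\m$ and $\m'$, with residue field $k$, and let $R$ be the localization of $E_0$ there. Assume that, for some integers $c$ and $\kappa$,
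\begin{enumerate}
\item[(i)] $R$ is Cohen-Macaulay of dimension $2m+2n+2-c$,

\item[(ii)] $\dim R/\m R \leq 2n+1-c$ and $\dim R/\m' R \leq 2m+1-c$, and

\item[(iii)] $K_E \equiv \kappa (1-s)^m (1-t)^n$ modulo $\fa$.
\end{enumerate}
Then for each integer $r$ there are perfect $R$-modules $M$ and $N$, of dimensions $2n+1-c$ and $2m+1-c$, such that $M \otimes_R N$ has finite length and $\chi(M,N) = \kappa r$. In particular $\dim M + \dim N = \dim R - c$.
\end{lem}

\begin{proof}
By Lemma \ref{modules}, choose resolutions $\bF$ over $A$ and $\bG$ over $A'$ with $\delta(\bF) = r$ and $\delta(\bG) = 1$. The complex $\bF \otimes_A R$ has length $2m+1$. It is exact off $V(\m R)$, which has codimension at least $2m+1$ by (i) and (ii). By (F3) it resolves a module $M$, and $M \neq 0$ by Nakayama's Lemma. The grade of $M$ is at least $2m+1$ and its projective dimension is at most $2m+1$. So $M$ is perfect of dimension $2n+1-c$. Likewise $\bG \otimes_{A'} R$ resolves a perfect module $N$ of dimension $2m+1-c$. The two supports meet only in the closed point, and
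\begin{equation*}
\chi(M,N) = \chi\big((\bF \otimes_k \bG) \otimes_{P_0} E_0\big).
\end{equation*}

The right side is additive in the graded $P$-module $E$. On the free module with a generator of degree $(i,j)$ its value is $\lambda_\bF(s^i)\lambda_\bG(t^j)$, by the K\"unneth formula. Hence Lemma \ref{lambda} and (iii) give
\begin{equation} \label{product}
\chi\big((\bF \otimes_k \bG) \otimes_{P_0} E_0\big) = (\lambda_\bF \otimes \lambda_\bG)(K_E) = \kappa\, \delta(\bF)\, \delta(\bG),
\end{equation}
which is $\kappa r$.
\end{proof}

If $E$ is the quotient of $P$ by a nonempty regular sequence of elements of degree $(0,0)$, then $K_E = 0$. This is the vanishing on reduced complexes that concludes the proof in \cite[\S 2]{PW}. Our rings are finite extensions of such quotients.

\section{Vanishing fails on covers of fiber products}

\begin{thm} \label{main}
Let $a$, $b$, $c$, $r$ be integers with $a > c \geq 1$ and $b > c$. There are a toric local ring $R$ over $k$ of dimension $a+b+c$ and perfect $R$-modules $M$ and $N$, of dimensions $a$ and $b$, such that $M \otimes_R N$ has finite length and $\chi(M,N) = r$. Moreover:
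\begin{enumerate}
\item[(i)] If $c$ is odd and $a \geq c+3$, or if $c$ and $r$ are even, then $R$ can be taken to be Gorenstein as well.

\item[(ii)] For $(a,b,c) = (2,2,1)$, such modules also exist over a normal Cohen-Macaulay local domain of dimension five, essentially of finite type over $k$, whose singular locus has dimension at most two.
\end{enumerate}
\end{thm}

\begin{cor}
The Vanishing Conjecture holds for all local rings of dimension $d$ if and only if $d \leq 4$. For every $d \geq 7$ it fails for a normal Gorenstein domain of dimension $d$.
\end{cor}

\begin{proof}[Proof of Corollary]
If $d \leq 4$, then one of the two modules has dimension at most one, and vanishing in that case is Foxby's theorem \cite{Fo}. If $d \geq 5$, apply the theorem with $(a,b,c,r) = (d-3,2,1,-1)$. Part (i) applies once $d \geq 7$.
\end{proof}

\begin{proof}[Proof of Theorem]
We begin with (ii), which is the simplest example. Take $m = n = c = 1$, and write $U = u_0u_1$ and $V = v_0v_1$. Let $w$ be a variable of degree $(-1,-1)$, and let $E$ be the quotient of $P[w]$ by the $2 \times 2$ minors of
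\begin{equation*}
\begin{pmatrix} U & w & y_1 \\ w & V & x_1 \end{pmatrix}.
\end{equation*}
These minors are also homogeneous when the variables of $P$ have degree one and $w$ has degree two. So $E_0/(\m + \m')E_0$ is a finite dimensional, positively graded $k$-algebra, and it is local with residue field $k$.

In the ring $P[w]/(w^2 - UV) = P \oplus Pw$, the elements $\rho_1 = wx_1 - y_1V$ and $\rho_2 = wy_1 - x_1U$ satisfy $w\rho_1 = -V\rho_2$ and $w\rho_2 = -U\rho_1$. They are independent over $P$, as their determinant is, up to sign, $\Delta = x_1^2U - y_1^2V$. We obtain a resolution
\begin{equation*}
0 \to P\rho_1 \oplus P\rho_2 \to P \oplus Pw \to E \to 0,
\end{equation*}
and so
\begin{equation*}
K_E = 1 + (st)^{-1} - t^{-1} - s^{-1} \equiv (1-s)(1-t) \pmod{\fa}.
\end{equation*}

The degree zero parts of the four free summands are the modules $S_i \otimes_k S'_j$ with $i, j \in \{0,1\}$. The module $S_1$ is isomorphic to the ideal $(x_0u_0, x_1u_0)$ of $A$, and the quotient by this ideal is a polynomial ring in two variables. Thus $S_1$ has depth three at $\m$, each $S_i \otimes_k S'_j$ has depth six at $\m + \m'$, and $R$ has depth at least five. As $E_0$ is finite over $P_0/(\Delta)$, the ring $R$ is Cohen-Macaulay of dimension five. Also $E_0/\m E_0$ is finite over $A'/(y_1^2V)$, so $\dim R/\m R \leq 2$; symmetrically $\dim R/\m' R \leq 2$. Lemma \ref{transfer} now provides $M$ and $N$.

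A prime of $R$ of height at most two contains neither $\m$ nor $\m'$, so it misses some monomial $\mu = x_iu_jy_{i'}v_{j'}$. The ring $E[1/\mu]$ is a Laurent polynomial ring over $E_0[1/\mu]$ in $x_i$ and $y_{i'}$. It is also a localization of a polynomial ring over the quotient of $k[U,V,w,x_1,y_1]$ by the minors above, because $k[u_0,u_1][1/u_j] = k[U, u_j^{\pm1}]$ and similarly for $V$. That quotient is the cone over the smooth cubic scroll, a three-dimensional isolated singularity. Hence $R$ is regular in codimension two. Being Cohen-Macaulay and local, it is a normal domain. This proves (ii).

We turn to the toric examples. Given an example $(R,M,N)$, we may replace $R$ by $R[z]$ and $M$ by $M[z]$, localize, and let $z$ act as zero on $N$. This raises $\dim R$ and $\dim M$ by one. It changes no Tor module, and it preserves the toric, Gorenstein and perfect properties. The same can be done with $N$. So it suffices to treat $a = b = c+1$ and, in the Gorenstein case with $c$ odd, $(a,b) = (c+3,c+1)$. Take $m = c$. Take $n = c+1$ in the last case and $n = c$ otherwise.

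Let $e, f, g, h$ be variables of degrees
\begin{equation*}
\deg e = -\deg f = (\tfrac14, \tfrac14), \qquad \deg g = -\deg h = (\tfrac14, -\tfrac14),
\end{equation*}
and map $k[x,u,y,v]$ to $k[e,f,g,h]$ by
\begin{equation*}
x \mapsto e^2g^2, \quad u \mapsto f^2h^2, \quad y \mapsto e^2h^2, \quad v \mapsto f^2g^2.
\end{equation*}
These images have degrees $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$. For $\sigma, \tau \in \{0,1\}$ let $C^{\sigma\tau}$ be the span of the monomials $e^{i_1}f^{i_2}g^{i_3}h^{i_4}$ with
\begin{equation*}
i_1 + i_2 = i_3 + i_4, \qquad i_1 \equiv i_2 \equiv \sigma, \quad i_3 \equiv i_4 \equiv \tau \pmod 2.
\end{equation*}
We compute their polynomials $K$ over $k[x,u,y,v]$, allowing half-integer exponents. Put
\begin{equation*}
\theta = (st)^{-1/2}(1-s)(1-t).
\end{equation*}
The ring $C^{00}$ is $k[x,u,y,v]/(xu-yv)$, and $C^{11} = efgh \cdot C^{00}$; both have $K = 0$. The module $C^{10}$ is generated by $efg^2$ and $efh^2$, of degrees $\pm(\frac12,-\frac12)$, and it equals $(f/e)(x,y)C^{00}$. It is resolved by the injective matrix $\left(\begin{smallmatrix} y & u \\ -x & -v \end{smallmatrix}\right)$, whose columns have degrees $\pm(\frac12,\frac12)$. So it has $K = -\theta$. The module $C^{01} = (h/g)(x,v)C^{00}$ is resolved by $\left(\begin{smallmatrix} v & u \\ -x & -y \end{smallmatrix}\right)$, with generators of degrees $\pm(\frac12,\frac12)$ and relations of degrees $\pm(\frac12,-\frac12)$. So it has $K = \theta$.

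For $1 \leq i \leq c$ let $C_i^{\sigma\tau}$ be a copy of $C^{\sigma\tau}$, in variables $e_i, f_i, g_i, h_i$, over $k[x_i,u_i,y_i,v_i]$. Let $P'$ be the polynomial ring on the remaining variables of $P$. Let $\varepsilon \in \{0,1\}$ have the parity of $c$, and set
\begin{equation*}
E^{\sigma\tau} = (x_0y_0)^{\varepsilon\sigma/2} (u_0v_0)^{\varepsilon\tau/2} \, P' \otimes_k C_1^{\sigma\tau} \otimes_k \cdots \otimes_k C_c^{\sigma\tau}.
\end{equation*}
By the choice of $\varepsilon$, all degrees in these finite $P$-modules lie in $\bZ^2$. Define
\begin{equation*}
E = E^{00} \oplus E^{10}, \qquad \widetilde{E} = E^{00} \oplus E^{10} \oplus E^{01} \oplus E^{11}.
\end{equation*}
The equations and congruences imposed on the exponents define groups, with $(\sigma,\tau)$ additive modulo two. So each of $E$ and $\widetilde{E}$ is spanned by all the monomials with nonnegative exponents in a lattice, and the same holds for $E_0$ and $\widetilde{E}_0$. In particular they are rings. Being finite over $P_0$ and positively graded by total degree in the monomials, $E_0$ and $\widetilde{E}_0$ each have one prime containing $\m$ and $\m'$. The localizations there are toric local rings.

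We check the hypotheses of Lemma \ref{transfer}. Both $E_0$ and $\widetilde{E}_0$ are finite extensions of
\begin{equation*}
E^{00}_0 = (A \otimes_k A')/(x_1u_1 - y_1v_1, \dots, x_cu_c - y_cv_c).
\end{equation*}
The $c$ equations form a regular sequence of degree $(0,0)$ on $P$, hence on $P_0$. With (F4) this gives hypothesis (i). Modulo $\m$ both rings are finite over $A'/(y_1v_1, \dots, y_cv_c)$. This defines the cone over a union of products of linear spaces in $\bP^n \times \bP^n$, each of dimension $2n-c$. Together with the symmetric statement for $\m'$, this gives hypothesis (ii). Tensoring the resolutions above, we find
\begin{equation*}
K_E = (st)^{\varepsilon/2}(-\theta)^c, \qquad K_{\widetilde{E}} = (st)^{\varepsilon/2}(-\theta)^c + (st)^{-\varepsilon/2}\theta^c.
\end{equation*}
For $n = c$, hypothesis (iii) therefore holds for $E$ with $\kappa = (-1)^c$. This proves the first assertion of the theorem. For $n = c$ even, it holds for $\widetilde{E}$ with $\kappa = 2$. For $c$ odd and $n = c+1$ we have
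\begin{equation*}
K_{\widetilde{E}} = (st)^{-(c+1)/2}(1-st)(1-s)^c(1-t)^c \equiv (1-s)^c(1-t)^{c+1} \pmod{\fa},
\end{equation*}
since $1 - st = (1-t) + t(1-s)$. So it holds with $\kappa = 1$.

To finish (i) we show that $\widetilde{E}_0$ is Gorenstein. Let $\omega$ be the monomial
\begin{equation*}
(x_0u_0y_0v_0)^{1 - \varepsilon/2} \prod_{i=1}^c e_if_ig_ih_i,
\end{equation*}
multiplied by $y_{c+1}v_{c+1}$ if $n = c+1$. It lies in $E^{11}_0$, and each variable occurs in it with the least positive exponent that the lattice allows. So $\omega$ divides, in $\widetilde{E}_0$, every monomial whose exponents are all positive. By (F4) the canonical ideal is principal.
\end{proof}

\begin{rem}
Adams operations show where these multiplicities come from. Let $R$, $M$, $N$ be one of the examples just obtained from Lemma \ref{transfer}, and let $\alpha$ be the class of $(\bF \otimes_k \bG) \otimes_{P_0} R$. The operations $\Psi^l$ of \cite{GS} are multiplicative and commute with pull-back. They act by $l^{m+1}$ on $K_0^o(\Spec \Pi)$, which is generated by a Koszul complex on $m+1$ elements. So $\delta(\Psi^l\bF) = l^{m+1}\delta(\bF)$, and similarly for $\bG$. Formula (\ref{product}) holds for arbitrary classes $[\bF]$ and $[\bG]$, and it gives
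\begin{equation*}
\chi(\Psi^l\alpha) = l^{m+n+2}\,\chi(M,N), \qquad m+n+2 < \dim R.
\end{equation*}
If $k$ is perfect of characteristic $p$, then by \cite[\S 1]{PW} we may replace $\Psi^p$ here by pull-back along Frobenius. Thus $\alpha$ has Dutta multiplicity zero, and all of $\chi(M,N)$ is contributed by the component of $[R]$ on which Frobenius acts by $p^{m+n+2}$.
\end{rem}

\section{Vanishing fails for prime ideals}

For a local ring $(R,\n)$ and a finite set $T$ of variables, let $R(T)$ be the localization of $R[T]$ at $\n R[T]$. Extension to $R(T)$ preserves lengths, dimensions, depths, projective dimensions and primality. The proof below uses the classical construction of generic Bourbaki sequences.

\begin{thm} \label{primes}
Let $R$ be a Cohen-Macaulay local domain, and let $M$ and $N$ be perfect modules whose tensor product has finite length. Suppose that $\dim M + \dim N \leq \dim R - 4$ and $\chi(M,N) \neq 0$. Then some $R' = R(T)$ has a prime $\fp$ such that $R'/\fp$ is perfect of dimension $\dim M + 1$, the module $R'/\fp \otimes_R N$ has finite length, and
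\begin{equation*}
\chi(R'/\fp, R' \otimes_R N) = \chi(M,N).
\end{equation*}
\end{thm}

\begin{cor}
Over some purely transcendental extension of $k$ there is a Gorenstein toric local ring $R$ of dimension $20$ with primes $\fp$ and $\fq$ such that $R/\fp$ and $R/\fq$ are perfect of dimension $8$, the ring $R/(\fp + \fq)$ has finite length, and $\chi(R/\fp, R/\fq) = -2$.
\end{cor}

\begin{proof}[Proof of Corollary]
Take $(a,b,c,r) = (7,7,6,-2)$ in Theorem \ref{main}(i). Apply Theorem \ref{primes} to replace $M$, and then again to replace $N$.
\end{proof}

\begin{proof}[Proof of Theorem]
Let $r_1, \dots, r_\nu$ be nonzero generators of $I = \ann M$. The height of $I$ is $g = \dim R - \dim M$, so $g - 3 > \dim N$. For $1 \leq i \leq g-3$ put $f_i = \sum_j T_{ij}r_j$. After inverting any $r_j$, the ideal $(f)$ has height $g-3$ and $R[T]/(f)$ becomes a polynomial ring over $R[1/r_j]$. By Krull's theorem no minimal prime of $(f)$ contains $I$. So $R[T]/(f)$ is Cohen-Macaulay, and the complement of $V(I)$ is a dense open set. This open set is covered by integral open sets that meet pairwise. Hence $R[T]/(f)$ is a domain.

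Replace $R$, $M$, $N$ by their extensions to $R(T)$, and put $D = R/(f)$. Then $f$ is a regular sequence, $D$ is a Cohen-Macaulay domain of dimension $\dim M + 3$, and $M$ is a $D$-module. A minimal prime of $N/(f_1, \dots, f_{i-1})N$ is extended from the ring in which only the first $i-1$ rows of variables are adjoined. Unless it is maximal it does not contain $I$, and so it does not contain $f_i$. It follows that $D \otimes_R N$ has finite length. Thus $\chi(-,N)$ is an additive function on $D$-modules, and $\chi(D,N) = 0$ by (F2).

Choose an exact sequence
\begin{equation*}
0 \to L \to D^{n_2} \to D^{n_1} \to D^{n_0} \to M \to 0
\end{equation*}
in which $L$ has rank $\rho \geq 2$. Then $L$ is a maximal Cohen-Macaulay $D$-module, it has finite projective dimension over $R$, and $\chi(L,N) = -\chi(M,N)$. On $W = \Spec D \setminus V(I)$ it is locally free with trivial determinant. The complement of $W$ has codimension three, so $\Gamma(W,\cO) = D$. We therefore have a map $\bigwedge^\rho L \to D$ that is an isomorphism over $W$.

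Let $l_1, l_2, \dots$ be finitely many generators of $L$. With new variables $T'$, put $z_i = \sum_j T'_{ij}l_j$ for $1 \leq i \leq \rho - 1$, and form the complex
\begin{equation} \label{bourbaki}
0 \to D[T']^{\rho-1} \to L[T'] \to D[T'].
\end{equation}
The first map is given by the $z_i$ and the second by wedging with $z_1 \wedge \cdots \wedge z_{\rho-1}$. Let $J$ be the image of the second map.

Cover $W$ by affine open sets on which some of the $l_j$ form a basis of $L$. Over such a set a linear change of the variables $T'$ turns (\ref{bourbaki}) into the Hilbert-Burch complex of a generic $\rho \times (\rho-1)$ matrix. There it is exact, and $J$ is a prime of height two that contracts to zero in $D$ \cite[2.11]{BV}. By (F3) the complex is exact everywhere. As $J$ has height at least two, the depth lemma shows that $D[T']/J$ is Cohen-Macaulay and that its associated primes have height two in $D[T']$. None of them contains $I$. Over $W$ the scheme $V(J)$ is covered by integral open sets that meet pairwise, so $J$ is prime.

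Finally pass to $R' = R(T')$, and let $\fp$ be the preimage in $R'$ of $JD(T')$. By (\ref{bourbaki}) the module $R'/\fp$ has finite projective dimension, and
\begin{equation*}
\chi(R'/\fp, R' \otimes_R N) = -\chi(L,N) = \chi(M,N) \neq 0.
\end{equation*}
So $\fp$ is a proper ideal. It is therefore prime, and $R'/\fp$ is Cohen-Macaulay of dimension $\dim D - 2 = \dim M + 1$.
\end{proof}

\end{document}
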